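\documentclass[11pt]{article}

\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\allowdisplaybreaks

\title{The Poincar\'e Inequality Implies Strong Mixing for Planar Spin Systems with an Application to Phase Coexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

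\begin{document}

\maketitle

\begin{abstract}
We consider spin systems on $\Z^2$ with finitely many spin values and a bounded interaction of finite range, which need not be translation invariant. We show that if a single infinite-volume Gibbs measure satisfies the Poincar\'e inequality, that is, if its Glauber dynamics has a spectral gap, then the Gibbs measure is unique and strong spatial mixing holds on all rectangles and for all boundary conditions. The converse is true as well. No monotonicity and no assumption on the temperature are used. It follows that no phase of any such model has a spectral gap at a point of phase coexistence. For translation invariant interactions it also follows that the Poincar\'e inequality implies the logarithmic Sobolev inequality, Gaussian concentration, and the existence of a finitary coding by an i.i.d.\ field.
\end{abstract}

\section{Introduction}\label{sec:intro}

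Functional inequalities such as the Poincar\'e inequality and the logarithmic Sobolev inequality are among the main tools in the study of lattice spin systems. They govern the relaxation of the Glauber dynamics and the fluctuations of observables, see e.g.\ \cite{Liggett,Martinelli}. The Poincar\'e inequality is the weaker of the two. It says that the dynamics has a spectral gap, or equivalently, that all time correlations in equilibrium decay at a common exponential rate.

These inequalities are well understood when they are required uniformly in the volume and in the boundary condition. In this form, \cite{SZ} proved that both are equivalent to the mixing condition of Dobrushin and Shlosman, and versions for cubes and other regular volumes were found in \cite{LuYau,MO}. Furthermore, \cite{MOS} showed that in two dimensions strong mixing on squares already follows from weak mixing. Each of these conditions controls the worst boundary condition from the start, and so each excludes a phase transition.

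However, the spectral gap of the infinite system is a property of one Gibbs measure $\mu$, and it is not clear that it says anything about boundary conditions that $\mu$ almost never produces. In particular, one may ask whether a phase with a spectral gap can coexist with another phase. On trees it can \cite{MSW}. On $\Z^d$, uniqueness has been derived from inequalities that are stronger than the Poincar\'e inequality \cite{Zitt} and from Gaussian concentration \cite{CR}. The droplet heuristic of \cite{HF} predicts for the Ising model that a coexisting phase relaxes exponentially fast if $d\ge3$, but not if $d=2$, and slow relaxation of the planar Ising model was proved in \cite{BM} by means of the Wulff construction. For general planar models, where the phases are not known and no theory of interfaces is available, the question has to our knowledge remained open.

In this work, we answer it for all bounded finite-range interactions on $\Z^2$. We prove that the Poincar\'e inequality for one Gibbs measure is equivalent to strong mixing on all rectangles. Thus, in the plane, the spectral gap of the infinite system belongs to the list of equivalent conditions mentioned above, and it rules out every other Gibbs measure, translation invariant or not.

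Section \ref{sec:setting} fixes the setting, gives examples, and records a decay of correlations that follows from the Poincar\'e inequality. The main theorem is stated in Section \ref{sec:main} and compared there with earlier results. Section \ref{sec:appl} draws consequences for phase coexistence, concentration, and codings. The proofs are collected in Section \ref{sec:proofs}.

\section{Gibbs measures and the Poincar\'e inequality}\label{sec:setting}

In this section we recall Gibbs measures and the two properties that we wish to compare.

We start with some notation. Distances in $\Z^2$ refer to the maximum norm $|\cdot|$. A rectangle is a product of two finite intervals of $\Z$, its side lengths are counted in sites, and $Q_m:=\{0,\dots,m-1\}^2$. For $V\subset\Z^2$ and an integer $w\ge0$ we write
\[
V^w:=\{x\in\Z^2:\dist(x,V)\le w\},
\]
so that $(V^w)^{w'}=V^{w+w'}$. The complement of $V$ is denoted by $V^{\mathsf c}$. Let $S$ be a finite set with $|S|\ge 2$ and $\Omega:=S^{\Z^2}$. The restriction of $\s\in\Omega$ to $V$ is $\s_V$, and it generates the $\s$-algebra $\F_V$. A function is local if it is $\F_V$-measurable for a finite $V$. For probability measures $\nu,\nu'$ on $\Omega$ and finite $U$, we write $\nu(f)$ for the integral of $f$ and set
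\[
\|\nu-\nu'\|_U:=\max_{E\in\F_U}|\nu(E)-\nu'(E)|,\qquad
W_U(\nu,\nu'):=\min\,\mathbb E\,\bigl|\{x\in U:\s_x\ne\s'_x\}\bigr|,
\]
where the minimum runs over all couplings $(\s,\s')$ of $\nu$ and $\nu'$.

Throughout this work, an \emph{interaction} is a family of functions $\Phi_A:S^A\to\R$, indexed by the finite sets $A\subset\Z^2$, such that $\Phi_A=0$ whenever the diameter of $A$ exceeds a fixed integer $r\ge1$, and
\[
\|\Phi\|:=\sup_{x\in\Z^2}\sum_{A\ni x}\|\Phi_A\|_\infty<\infty .
\]
Translation invariance is not assumed. We put $\partial V:=V^r\setminus V$. For finite $V$ and $\xi\in\Omega$, let $\g_V^\xi$ be the probability measure on $\{\s:\s_{V^{\mathsf c}}=\xi_{V^{\mathsf c}}\}$ with weights proportional to $\exp(-\sum_{A\cap V\neq\emptyset}\Phi_A(\s_A))$. We say that a probability measure $\nu$ on $\Omega$ is \emph{Gibbs in $V$} if $\xi\mapsto\g_V^\xi$ is its conditional distribution given $\F_{V^{\mathsf c}}$. A \emph{Gibbs measure} is Gibbs in every finite set. With $b:=2\|\Phi\|+\log|S|$, the following standard facts are immediate from the definition.
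\begin{enumerate}
\item[(G1)] The measure $\g_V^\xi$ is Gibbs in $V$, and its marginal on $V$ depends only on $\xi_{\partial V}$.
\item[(G2)] If $\nu$ is Gibbs in $V$ and $U\subset V$, then $\nu(\,\cdot\,|E)$ is Gibbs in $U$ for all $E\in\F_{U^{\mathsf c}}$ with $\nu(E)>0$.
\item[(G3)] If $\nu$ is Gibbs in $V$ and $U\subset V$, then every configuration on $U$ has probability at least $e^{-b|U|}$, and changing one of its spins changes this probability by a factor of at most $e^b$.
\end{enumerate}

For $x\in\Z^2$ let $E_xf(\xi):=\g^\xi_{\{x\}}(f)$. If $\mu$ is a Gibbs measure, $E_x$ is an orthogonal projection in $L_2(\mu)$.

\begin{definition}
A Gibbs measure $\mu$ satisfies the Poincar\'e inequality if there is a $C_P\in(0,\infty)$ such that, for all local $f$,
\begin{align}\label{PI}
\Var_\mu(f)\le C_P\,\E(f),\qquad\text{where}\quad \E(f):=\sum_{x\in\Z^2}\|f-E_xf\|_{L_2(\mu)}^2 .
\end{align}
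\end{definition}

Inequality \eqref{PI} means that the heat-bath generator $\sum_x(E_x-I)$ has a spectral gap in $L_2(\mu)$. Any other reversible single-site dynamics whose rates are bounded away from $0$ and $\infty$ has a comparable Dirichlet form, and hence leads to the same notion.

\begin{definition}
An interaction is strongly mixing on rectangles if there are $C,\beta>0$ such that, for all rectangles $V$, all nonempty $\Delta\subset V$, and all $\xi,\xi'\in\Omega$,
\begin{align}\label{SM}
\|\g_V^\xi-\g_V^{\xi'}\|_\Delta\le C\sum_{y\in\partial V:\ \xi_y\ne\xi'_y}e^{-\beta\dist(y,\Delta)} .
\end{align}
\end{definition}

\begin{example}
The Ising and Potts models, ferromagnetic or antiferromagnetic, belong to our setting at every positive temperature and in every external field. The same is true for clock models and for models with competing or many-body couplings of finite range.
\end{example}

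\begin{example}
Since translation invariance is not required, every single realization of a spin glass or of a random field model with bounded disorder is covered. Models with hard constraints are not covered, because they violate (G3).
\end{example}

It is well known that a spectral gap forces spatial correlations to decay. We need the following form of this fact, in which the size of $\Delta$ does not appear.

\begin{proposition}\label{prop:rho}
Let $\mu$ be a Gibbs measure satisfying \eqref{PI}. Then there are $a>0$ and $w_0\geq 1$ such that, for all finite $\Delta$, all $w\ge w_0$, all $\F_\Delta$-measurable $f$, and all $\F_{(\Delta^w)^{\mathsf c}}$-measurable $g\in L_2(\mu)$,
\begin{align}\label{rho}
|\mu(fg)-\mu(f)\mu(g)|\le e^{-aw}\,\|f\|_{L_2(\mu)}\|g\|_{L_2(\mu)} .
\end{align}
\end{proposition}

Fixing the boundary condition of a square of side $L$ corresponds to a density $g$ that may be as large as $e^{8brL}$. This is exponential in $L$, like the gain in \eqref{rho}, but with a larger constant. Hence \eqref{rho} does not directly bound the influence of a boundary condition.

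\section{A strong mixing theorem}\label{sec:main}

We can now state our main result.

\begin{theorem}\label{thm:main}
For every interaction on $\Z^2$ as in Section \ref{sec:setting}, the following statements are equivalent:
\begin{enumerate}
\item[(i)] Some Gibbs measure satisfies the Poincar\'e inequality \eqref{PI}.
\item[(ii)] The interaction is strongly mixing on rectangles.
\end{enumerate}
If they hold, then the Gibbs measure is unique, and there are $C,\beta>0$ such that, for all finite $V$, all nonempty $\Delta\subset V$, and all $\xi,\xi'\in\Omega$,
\begin{align}\label{WM}
\|\g_V^\xi-\g_V^{\xi'}\|_\Delta\le C\,|\Delta|\,e^{-\beta\dist(\Delta,V^{\mathsf c})} .
\end{align}
\end{theorem}

The implication (ii)$\Rightarrow$(i) is classical. Our proof of (i)$\Rightarrow$(ii), which gives no explicit constants, has four stages. First, an entropy argument shows that a \emph{typical} boundary condition affects only a vanishing fraction of the spins in a large square. Second, we extend this to \emph{all} boundary conditions. Here \eqref{PI} bounds a large deviation in a square of side $L$ by $e^{-\kappa L}$, whereas imposing a boundary condition costs at most $e^{-8brL}$. The two exponents have the same order precisely because the dimension is two, and we construct a test function for which $\kappa$ is as large as we like. Third, a bootstrap shows that the boundary is felt only in a polynomially thin layer. Fourth, this layer is cut by using (G3).

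The following examples relate Theorem \ref{thm:main} to earlier results.

\begin{example}
In \cite{SZ,LuYau,MO}, strong mixing is characterized by a Poincar\'e inequality for the measures $\g_V^\xi$ with a constant that is uniform in $V$ and $\xi$. Such a family of inequalities gives \eqref{PI} in the limit. Theorem \ref{thm:main} shows that in the plane the limiting inequality is already sufficient.
\end{example}

\begin{example}
The theorem of \cite{MOS} derives strong mixing on squares from weak mixing, which is an exponential bound that holds uniformly over all boundary conditions. Our fourth stage follows its idea that a boundary layer in the plane is essentially one-dimensional. The first three stages are needed because \eqref{PI} contains no such uniform bound.
\end{example}

\begin{example}
For the planar Ising model below the critical temperature, \cite{BM} proves that the spectral gap in a square of side $L$ with plus boundary condition is at most of order $1/L$, up to logarithms. The test function, which is attributed there to H.-T.~Yau, forces a droplet of the minus phase and varies essentially only along interfaces. Our second stage adopts this idea. The new difficulty is that we do not know the phases, so that an order parameter with a range of values that no phase can take has to be extracted from \eqref{PI} itself. Unlike \cite{BM}, we obtain no rate at which finite-volume gaps close.
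\end{example}

\begin{example}
For unbounded spins, \cite{Zitt} proves uniqueness under finite-volume inequalities that lie strictly between the Poincar\'e and the logarithmic Sobolev inequality. For finite spins, \cite{CR} shows that Gaussian concentration implies uniqueness among translation invariant Gibbs measures. Neither result applies under \eqref{PI} alone. On the other hand, \eqref{PI} cannot be weakened to $\Var_\mu(f)\le C\sum_x\|f-E_xf\|_\infty^2$ in Theorem \ref{thm:main}, since by \cite{CCKR} this inequality holds for the plus phase of the Ising model at low temperature.
\end{example}

\section{Applications}\label{sec:appl}

In this section, we first apply Theorem \ref{thm:main} to systems with several phases. We then combine it with known consequences of strong and weak mixing.

\subsection{Absence of a spectral gap at phase coexistence}

\begin{corollary}\label{cor:coex}
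If an interaction on $\Z^2$ has more than one Gibbs measure, then the Glauber dynamics has no spectral gap in $L_2(\mu)$ for any of its Gibbs measures $\mu$.
\end{corollary}

For instance, the planar Potts model with more than four states has a discontinuous transition \cite{DGHMT}. At the transition point the disordered phase has exponentially decaying spatial correlations. Nevertheless, by Corollary \ref{cor:coex} neither this phase nor any ordered phase has a spectral gap.

\subsection{Logarithmic Sobolev inequality and concentration}

In general, a Poincar\'e inequality yields only exponential tails. For planar spin systems it improves itself. We write $\delta_x(f)$ for the largest change of $f$ that is caused by changing the spin at $x$.

\begin{corollary}\label{cor:lsi}
Let the interaction be translation invariant and let $\mu$ be a Gibbs measure satisfying \eqref{PI}. Then there is a $C<\infty$ such that, for all non-constant local $f$ and all $s>0$,
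\begin{align}\label{LSI}
\mu(f^2\log f^2)-\mu(f^2)\log\mu(f^2)\le C\,\E(f)
\end{align}
and
\[
\mu\bigl(f\ge\mu(f)+s\bigr)\le\exp\Bigl(-\frac{s^2}{C\sum_x\delta_x(f)^2}\Bigr).
\]
\end{corollary}

\subsection{Finitary codings}

A random field is a finitary factor of an i.i.d.\ field if it is a translation equivariant function of the latter, and each spin is almost surely determined by a finite, random window of the input. In \cite{CGT} it is asked whether Gaussian concentration forces such a representation. For planar Gibbs measures, the Poincar\'e inequality does.

\begin{corollary}\label{cor:ffiid}
Under the assumptions of Corollary \ref{cor:lsi}, $\mu$ is translation invariant and is a finitary factor of an i.i.d.\ field.
\end{corollary}

\section{Proofs}\label{sec:proofs}

\subsection{Proofs of Section \ref{sec:setting}}

The first half of the next proof is the detectability lemma of \cite{AALV}, with the argument of \cite{AAV}.

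\begin{proof}[Proof of Proposition \ref{prop:rho}]
All norms are those of $L_2(\mu)$. If $|x-y|>r$, then $E_x$ and $E_y$ commute, since both products integrate with respect to $\g_{\{x,y\}}$. We split $\Z^2$ into the $n_0:=(r+1)^2$ cosets of $(r+1)\Z^2$. For local $f$, let $Tf$ be obtained by applying all $E_x$ of the first coset, then all $E_x$ of the second coset, and so on. A projection $E_x$ acts trivially unless the current function depends on $\s_x$, and each coset enlarges the set of relevant sites by at most its $r$-neighborhood. Thus, if $f$ is $\F_\Delta$-measurable, then $Tf$ is $\F_U$-measurable for $U:=\Delta^{n_0r}$.

Enumerate $U$ coset by coset as $x_1,\dots,x_n$, and put $f_0:=f$, $f_l:=E_{x_l}f_{l-1}$, and $P_x:=I-E_x$. Then $f_n=Tf$ and $\sum_l\|P_{x_l}f_{l-1}\|^2=\|f\|^2-\|Tf\|^2$. Fix $x=x_k$, so that $P_xf_k=0$. For $l>k$ we have $\|P_xf_l\|\le\|P_xf_{l-1}\|$ if $|x_l-x|>r$, and $\|P_xf_l\|\le\|P_xf_{l-1}\|+\|P_{x_l}f_{l-1}\|$ otherwise. Therefore
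\[
\|P_xTf\|\le\sum_{l:\,|x_l-x|\le r}\|P_{x_l}f_{l-1}\| .
\]
Since $P_xTf=0$ for $x\notin U$, the Cauchy--Schwarz inequality gives $\E(Tf)\le(2r+1)^4(\|f\|^2-\|Tf\|^2)$. If $\mu(f)=0$, then $\mu(Tf)=0$, and \eqref{PI} yields $\|Tf\|\le q\|f\|$ with a $q\in(0,1)$ that depends only on $r$ and $C_P$.

Now let $k:=\lfloor w/(n_0r)\rfloor$ and assume without loss of generality that $\mu(f)=0$. The function $T^kf$ arises from $f$ by projections $E_x$ with $x\in\Delta^w$, and each of them fixes $g$. Hence $|\mu(fg)|=|\mu(g\,T^kf)|\le q^k\|f\|\|g\|$. For $w\ge w_0:=n_0r$ we have $k\ge w/(2n_0r)$, and \eqref{rho} follows.
\end{proof}

\subsection{Proofs of Section \ref{sec:main}}

In the following five lemmas, $\mu$ is a Gibbs measure satisfying \eqref{PI}, and $a$ is the constant in \eqref{rho}. We often couple two measures \emph{successively} on disjoint sets, that is, we couple their conditional laws on each set given the spins sampled so far. If the two measures are Gibbs in $V$, then by (G2) these conditional measures are Gibbs in the part of $V$ that has not yet been sampled.

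The first lemma converts closeness in Hamming distance on an annulus into closeness in total variation inside the annulus. We write $d_H$ for the Hamming distance.

\begin{lemma}\label{lem:hamming}
There are $t,c>0$ such that the following holds for all sufficiently large $w$. Let $\Delta$ be finite and nonempty, $A:=\Delta^{2w}\setminus\Delta^w$, and let $\nu$ be Gibbs in $\Delta^{2w}$.
\begin{enumerate}
\item[(i)] There is a set $\N\subset S^A$ with $\mu(\s_A\notin\N)\le e^{-cw}$ such that, for all $E\in\F_\Delta$,
\[
\nu\bigl(E\cap\{d_H(\s_A,\N)\le tw^2\}\bigr)\le\mu(E)+e^{-cw}.
\]
\item[(ii)] If $\nu$ and $\mu$ can be coupled so that the probability of more than $tw^2$ disagreements in $A$ is at most $\pi$, then $\|\nu-\mu\|_\Delta\le\pi+2e^{-cw}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:hamming}]
Let $V_k:=\Delta^{w+kr}$. The layers $\Gamma_k:=\partial V_{k-1}=V_k\setminus V_{k-1}$, $1\le k\le\lfloor w/r\rfloor$, are disjoint subsets of $A$. Let $f_k(\s)$ be the ratio of the $\nu$-probability and the $\mu$-probability of $\s_{\Gamma_k}$. By (G3), changing one spin changes $\log f_k$ by at most $2b$. We define
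\[
\N:=\{f_k\le e^{aw/4}\text{ for all }k\},\qquad t:=\frac{a}{16br},\qquad c:=\frac a8 .
\]
Since $\mu(f_k)=1$, Markov's inequality gives $\mu(\s_A\notin\N)\le we^{-aw/4}\le e^{-cw}$.

If $\s_A$ differs from an element of $\N$ in at most $tw^2$ sites, then one of the layers contains at most $2rtw$ of these sites, and for this layer $\log f_k(\s)\le aw/4+4brtw=aw/2$. Let $G_k$ be the event that $k$ is the largest index with $f_k\le e^{aw/2}$. These events are disjoint, they cover $\{d_H(\s_A,\N)\le tw^2\}$, and $G_k\in\F_{V_{k-1}^{\mathsf c}}$. The function $g_k:=f_k\cdot\nu(G_k|\F_{\Gamma_k})$ is $\F_{\Gamma_k}$-measurable and satisfies $0\le g_k\le e^{aw/2}$ and $\mu(g_k)=\nu(G_k)$. For $E\in\F_\Delta$, the function $\s\mapsto\g_{V_{k-1}}^\s(E)$ is $\F_{\Gamma_k}$-measurable by (G1). As both measures are Gibbs in $V_{k-1}$, we obtain from \eqref{rho}
\[
\nu(E\cap G_k)=\nu\bigl(\one_{G_k}\g_{V_{k-1}}(E)\bigr)=\mu\bigl(g_k\,\g_{V_{k-1}}(E)\bigr)=\mu(g_k\one_E)\le\nu(G_k)\mu(E)+e^{-aw/2}.
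\]
Summing over $k$ proves (i). Under the assumption of (ii) we have $\nu(d_H(\s_A,\N)>tw^2)\le\pi+e^{-cw}$, and hence (ii) follows from (i).
\end{proof}

We measure the influence of a boundary condition $\xi$ on a square $B$ by
\[
u_B(\xi):=|B|^{-1}\,W_B(\g_B^\xi,\mu)\in[0,1].
\]
This function is $\F_{\partial B}$-measurable. The next lemma shows that it is typically small. Since $\mu$ need not be translation invariant, we average over the position of $B$. The proof combines a saturation of entropy with the decay of correlations, in the spirit of \cite{BH}.

\begin{lemma}\label{lem:typical}
Every sequence of squares whose sides tend to infinity has a subsequence $(\Lambda_i)$ such that
\[
\lim_{m\to\infty}\ \limsup_{i\to\infty}\ \frac1{|\Lambda_i|}\sum_{x\in\Lambda_i}\mu(u_{x+Q_m})=0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:typical}]
\textbf{Averaged Entropies.}
Let $H$ denote Shannon entropy under $\mu$. By a diagonal argument we pass to a subsequence along which
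\[
h_V(U):=\lim_{i\to\infty}\frac1{|\Lambda_i|}\sum_{x\in\Lambda_i}H\bigl(\s_{x+U}\,\big|\,\F_{(x+V)^{\mathsf c}}\bigr)
\]
exists for all finite $U\subset V$. This quantity lies in $[0,|U|\log|S|]$ and is invariant under simultaneous translations of $U$ and $V$. It is increasing in $V$, it is increasing and subadditive in $U$, and for disjoint $U,U'\subset V$ it obeys the chain rule
\begin{align}\label{chain}
h_V(U\cup U')=h_V(U)+h_{V\setminus U}(U').
\end{align}

A horizontal \emph{bar} of length $n$ is a translate $I$ of $\{0,\dots,n-1\}\times\{0,\dots,r-1\}$. Its \emph{$k$-sleeve} $I[k]$ is obtained by adding $k$ rows of length $n$ above and below $I$. Vertical bars and their sleeves are defined analogously. Let $s_1$ be the supremum of $h_{I[k]}(I)/n$ over all $n$, $k$, and horizontal bars $I$ of length $n$, and let $s_2$ be the same supremum for vertical bars. Both are at most $r\log|S|$.

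Fix $\e>0$. In each direction we choose a bar and a sleeve that attain the supremum up to $\e$. Cutting a long bar into copies of the chosen bar and a remainder, and using \eqref{chain}, we find $k$ and $C_\e$ such that every bar $I$ of direction $j\in\{1,2\}$ and length $n$ satisfies
\begin{align}\label{lower}
h_V(I)\ge(s_j-\e)n-C_\e\qquad\text{whenever } I[k]\subset V .
\end{align}
Now assume in addition that $V$ is a square of side $N$, and let $I'$ be the bar of length $N$ in $V$ that extends $I$. Since $V$ is contained in a sleeve of $I'$, we have $h_V(I')\le s_jN$. The set $I'\setminus I$ consists of at most two bars, whose $k$-sleeves are disjoint and lie in $V\setminus I$. Hence \eqref{chain} and \eqref{lower} give
\begin{align}\label{upper}
h_V(I)=h_V(I')-h_{V\setminus I}(I'\setminus I)\le s_jn+\e N+2C_\e .
\end{align}

\textbf{Saturation.}
Fix $\theta\in(0,1)$. For large $m$ let $w:=\lfloor\theta m/16\rfloor$ and $B:=Q_m$, let $\Delta$ be the square with $\Delta^{2w}=B$, and put $\Gamma:=\partial(\Delta^w)$ and $V:=B^{r+w}$. The ring $\Gamma$ consists of four $r\times r$ corners and four bars of length $n:=m-2w$. For large $m$, the side of $V$ is at most $2m$, and the $k$-sleeve of each of these bars lies in $B$ and misses the other three bars. By \eqref{chain} and \eqref{lower}, and by subadditivity and \eqref{upper}, we get
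\begin{align*}
h_B(\Gamma)&\ge2(s_1+s_2)n-4\e m-4C_\e,\\
h_V(\Gamma)&\le2(s_1+s_2)n+8\e m+8C_\e+4r^2\log|S| .
\end{align*}
Since $\e$ was arbitrary, we conclude that
\begin{align}\label{saturation}
h_V(\Gamma)-h_B(\Gamma)=o(m)\qquad\text{as }m\to\infty .
\end{align}

\textbf{Removing the Outer Conditioning.}
We translate $\Delta$, $\Gamma$, $B$, and $V$ by $x$ without changing the notation. For $z\in S^\Gamma$ let
\[
\pi_z:=\mu(\s_\Gamma=z),\qquad p_z:=\mu(\s_\Gamma=z\,|\,\F_{B^{\mathsf c}}),\qquad q_z:=\mu(\s_\Gamma=z\,|\,\F_{V^{\mathsf c}}),
\]
and write $Z:=\s_\Gamma$. Then
\[
J_x:=\mu\bigl(\log(p_Z/q_Z)\bigr)=H(Z|\F_{V^{\mathsf c}})-H(Z|\F_{B^{\mathsf c}}).
\]
Since $\mu(q_Z/p_Z)=1$, the negative part of $\log(p_Z/q_Z)$ has mean at most $1$, and therefore
\begin{align}\label{jtail}
\mu\bigl(p_Z>e^{aw/4}q_Z\bigr)\le\frac{4(J_x+1)}{aw}.
\end{align}
Next, consider the $\F_{B^r}$-measurable functions $\varphi_z:=\sqrt{p_z}\,\one\{p_z>e^{aw/2}\pi_z\}$. We have $\mu(\varphi_z^2)\le\pi_z$, and the inequalities of Cauchy--Schwarz and Markov give $\mu(\varphi_z)^2\le\pi_ze^{-aw/2}$. Applying \eqref{rho} to the set $B^r$, we see that $\bar\varphi_z:=\mu(\varphi_z|\F_{V^{\mathsf c}})$ satisfies
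\[
\mu(\bar\varphi_z^2)\le\mu(\varphi_z)^2+e^{-2aw}\mu(\varphi_z^2)\le2\pi_ze^{-aw/2}.
\]
Consequently,
\begin{align*}
\mu\bigl(e^{aw/2}\pi_Z<p_Z\le e^{aw/4}q_Z\bigr)
&=\sum_z\mu\bigl(p_z\one\{e^{aw/2}\pi_z<p_z\le e^{aw/4}q_z\}\bigr)
\le e^{aw/8}\sum_z\mu\bigl(\sqrt{q_z}\,\bar\varphi_z\bigr)\\
&\le e^{aw/8}\Bigl(\sum_z\mu(q_z)\Bigr)^{1/2}\Bigl(\sum_z\mu(\bar\varphi_z^2)\Bigr)^{1/2}\le2e^{-aw/8}.
\end{align*}
Together with \eqref{jtail} this shows
\begin{align}\label{itail}
\mu\bigl(p_Z>e^{aw/2}\pi_Z\bigr)\le\frac{4(J_x+1)}{aw}+2e^{-aw/8}.
\end{align}

\textbf{Conclusion.}
For fixed $\xi$ let $f(\s):=p_{\s_\Gamma}(\xi)/\pi_{\s_\Gamma}$. Both $\g_B^\xi$ and $\mu$ are Gibbs in $\Delta^w$, so that $\g_B^\xi(E)=\mu(f\one_E)$ for $E\in\F_\Delta$. Applying \eqref{rho} to $f\one\{f\le e^{aw/2}\}$ yields
\[
\|\g_B^\xi-\mu\|_\Delta\le\g_B^\xi\bigl(f>e^{aw/2}\bigr)+e^{-aw/2}.
\]
The $\mu$-average over $\xi$ of the first term on the right is the probability in \eqref{itail}. Moreover, we have $u_B(\xi)\le|B\setminus\Delta|/|B|+\|\g_B^\xi-\mu\|_\Delta$ and $|B\setminus\Delta|/|B|\le8w/m\le\theta/2$. Hence
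\[
\mu(u_{x+Q_m})\le\frac\theta2+\frac{4(J_x+1)}{aw}+3e^{-aw/8}.
\]
The average of $J_x$ over $\Lambda_i$ converges to $h_V(\Gamma)-h_B(\Gamma)$. Since $\theta$ was arbitrary, \eqref{saturation} gives the assertion.
\end{proof}

The following lemma is the core of the argument. It passes from typical to arbitrary boundary conditions. Let $\omega(L)$ be the supremum of $u_\Lambda(\xi)$ over all squares $\Lambda$ of side $L$ and all $\xi$. By convexity,
\begin{align}\label{omega}
W_\Lambda(\nu,\mu)\le\omega(L)L^2\qquad\text{for every $\nu$ that is Gibbs in a square $\Lambda$ of side $L$.}
\end{align}

\begin{lemma}\label{lem:all}
We have $\omega(L)\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:all}]
Suppose that there are $\alpha\in(0,1]$, squares $\Lambda_i$ of sides $L_i\to\infty$, and $\xi_i\in\Omega$ with $u_{\Lambda_i}(\xi_i)\ge\alpha$. We may assume that Lemma \ref{lem:typical} holds along this sequence.

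\textbf{Choice of the Constants.}
With $t$ from Lemma \ref{lem:hamming}, we put $\theta:=\min\{\alpha/100,\,t/6000\}$ and $K:=\lceil64/\alpha\rceil$. Next we fix $m\ge2r/\theta$ such that the upper limit in Lemma \ref{lem:typical} is at most $\theta^4$, and we set $p:=m+r$ and $M:=32rm/\theta^2$. Then we choose $\e\in(0,1)$ so small that
\begin{align}\label{epschoice}
\frac{\alpha}{80p\sqrt{2eC_PM\e}}\ge9br,
\end{align}
and we let $n:=\lceil9/(\theta^2\e)\rceil$. A large integer $j_0$ will be chosen below. None of these constants depends on $i$. Finally we take $i$ large and drop it from the notation.

\textbf{Cells and Boxes.}
We tile $\Z^2$ by the \emph{cells} $C=x+Q_p$, where $x$ runs through one coset of $p\Z^2$, and we call $B_C:=x+Q_m$ the \emph{block} of $C$. The set $\partial B_C$ meets no block and has at most $8rm$ sites, and every site lies in $\partial B_C$ for at most four cells. A cell $C$ is \emph{bad} for $\s$ if $u_{B_C}(\s)>\theta$. For a finite union $U$ of cells, let $X_U(\s)$ be the fraction of its cells that are bad.

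Let $\nu$ be Gibbs in the union of the blocks of $U$. Given all other spins, these blocks are independent with laws $\g_{B_C}$. Hence they can be coupled with independent samples of the block marginals of $\mu$ at an expected Hamming cost of at most $|U|(\theta+\nu(X_U))$. The same applies to $\mu$, and at most $\theta|U|$ sites of $U$ lie outside the blocks. Thus
\begin{align}\label{blocks}
W_U(\nu,\mu)\le|U|\bigl(3\theta+\nu(X_U)+\mu(X_U)\bigr).
\end{align}

We group the cells into nested tilings by \emph{boxes}, where a box of level $j$ consists of $K^j\times K^j$ cells. Let $\Lambda'$ be the union of the boxes $Q$ of level $j_0+n$ with $Q^r\subset\Lambda$. Let $N$ be its number of cells and $N_j:=NK^{-2j}$ its number of boxes of level $j$. As $i\to\infty$ we have $|\Lambda'|/|\Lambda|\to1$, and in particular $N\ge L^2/(2p^2)$. By averaging over the $p^2$ cosets, we can choose the coset so that the mean of $\mu(u_{B_C})$ over the cells of $\Lambda'$ is at most $3\theta^4$. Then
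\begin{align}\label{mumean}
\mu(X_{\Lambda'})\le3\theta^3 .
\end{align}
Applying \eqref{blocks} to $\g_\Lambda^\xi$ and $\Lambda'$ gives $\g_\Lambda^\xi(X_{\Lambda'})\ge3\alpha/4$ for large $i$, and hence $\g_\Lambda^\xi(X_{\Lambda'}\ge\alpha/2)\ge\alpha/4$. Since $|\partial\Lambda|\le8rL$, (G1) and (G3) imply
\begin{align}\label{surface}
\mu\bigl(X_{\Lambda'}\ge\alpha/2\bigr)\ge\frac\alpha4\,e^{-8brL}.
\end{align}
We will contradict this estimate.

\textbf{The Test Function.}
From now on, $j$ ranges over $j_0,\dots,j_0+n-1$. For a box $Q$, let $Q^+$ be the union of $Q$ and its eight neighbors of the same level, and call the box of the next level that contains $Q$ its parent. A box $Q\subset\Lambda'$ is \emph{regular} if $Q^+$ lies in the parent of $Q$ and $\mu(X_{Q^+})\le\theta^2$. This notion does not depend on $\s$. By \eqref{mumean} and Markov's inequality, the fraction of irregular boxes at each level is at most $4/K+3\theta\le\alpha/8$.

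Let $\psi$ be equal to $0$ on $[0,2\theta]$, equal to $1$ on $[3\theta,1]$, and linear in between. We define
\[
F:=\frac1n\sum_j\frac1{N_j}\sum_{Q\text{ regular of level }j}\psi(X_Q).
\]
If $X_{\Lambda'}\ge\alpha/2$, then at each level at least a fraction $\alpha/2-3\theta$ of the boxes have $X_Q\ge3\theta$, so that $F\ge\alpha/4$. Moreover, $\psi(s)\le s/(2\theta)$ and \eqref{mumean} give $\mu(F)\le3\theta^2/2$. We thus have
\begin{align}\label{Ffacts}
\mu(F\ge\alpha/4)\ge\frac\alpha4\,e^{-8brL}\qquad\text{and}\qquad\mu(F\le\alpha/8)\ge\frac12 .
\end{align}

For local $f$ let $|\nabla f|^2(\s):=\sum_x\max_{\s'}(f(\s)-f(\s'))^2$, where $\s'$ agrees with $\s$ outside $x$. Call a regular box \emph{critical} for $\s$ if $X_Q(\s)\in[\theta,4\theta]$. Let $\tau_C(\s)$ be the fraction of the $n$ levels at which the cell $C$ lies in a critical box, and put
\[
T:=\frac1N\sum_{C\subset\Lambda'}\tau_C=\frac1n\sum_j\frac{|\{\text{critical boxes of level }j\}|}{N_j}\le1 .
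\]
A single spin changes $X_Q$ by at most $4K^{-2j}$, which is at most $\theta$ if $j_0$ is large. Hence it can change $\psi(X_Q)$ only if $Q$ is critical. The spin at $x$ therefore changes $F$ by at most $(\theta N)^{-1}\sum_{C:\,x\in\partial B_C}\tau_C$. This sum has at most four terms and $\tau_C\le1$, so that
\begin{align}\label{gradient}
|\nabla F|^2\le\frac{4\cdot8rm}{\theta^2N^2}\sum_C\tau_C=\frac{M\,T}{N}.
\end{align}
Our next goal is to show that $T$ is of order $\e$, except on an event whose probability is exponentially small in the \emph{volume}.

\textbf{A Forbidden Range.}
For a regular box $Q$ of level $j$ let $A_Q:=\{X_Q\ge\theta,\ X_{Q^+}\le6\theta\}$. We claim that, if $j_0$ is large enough,
\begin{align}\label{forbidden}
\nu(A_Q)\le\e\qquad\text{for every $\nu$ that is Gibbs in $Q^+$.}
\end{align}
Let $\ell:=pK^j$ be the side of $Q$, $\Delta:=Q^r$, and $w:=\lfloor\ell/3\rfloor$. For large $j_0$ we have $w\ge\ell/4$ and $\Delta^{2w}\subset Q^+$. Let $A$ and $\N$ be given by Lemma \ref{lem:hamming} for $\nu$. We may assume $\nu(A_Q)>0$. The event $A_Q$ does not depend on any spin inside a block, so by (G2) the estimate \eqref{blocks} applies to $\tilde\nu:=\nu(\,\cdot\,|A_Q)$. It gives
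\[
W_{Q^+}(\tilde\nu,\mu)\le9\ell^2(3\theta+6\theta+\theta^2)\le1440\,\theta w^2\le tw^2/4 .
\]
By Markov's inequality, $\tilde\nu(d_H(\s_A,\N)\le tw^2)\ge3/4-e^{-cw}\ge1/2$. Since $A_Q\subset\{X_Q\ge\theta\}\in\F_\Delta$, Lemma \ref{lem:hamming} (i) yields
\[
\nu(A_Q)\le2\mu(X_Q\ge\theta)+2e^{-cw}.
\]
Regularity gives $\mu(X_Q)\le9\theta^2\le\theta/2$. As in \eqref{gradient} we find $|\nabla X_Q|^2\le32rmK^{-2j}$, and so \eqref{PI} and Chebyshev's inequality show that $\mu(X_Q\ge\theta)\le4C_PMK^{-2j}$. This proves \eqref{forbidden}.

\textbf{Counting the Critical Boxes.}
Let $Y_j$ be the number of regular boxes of level $j$ for which $A_Q$ occurs. We bound its exponential moment by splitting the sum into interlaced classes and using Jensen's inequality, as is done for mixing processes in \cite{MM,HS}. We form $16$ classes according to the two indices of a box modulo $4$, and write $Y_{j,1},\dots,Y_{j,16}$ for the corresponding sums. If $Q'\ne Q$ lie in the same class, then $A_{Q'}\in\F_{(Q^+)^{\mathsf c}}$. Removing one box at a time by \eqref{forbidden}, we obtain $\mu(e^{Y_{j,l}})\le(1+2\e)^{N_j}$. Hence
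\[
\mu\bigl(e^{Y_j/16}\bigr)\le\frac1{16}\sum_{l=1}^{16}\mu\bigl(e^{Y_{j,l}}\bigr)\le e^{2\e N_j}
\qquad\text{and}\qquad
\mu\bigl(Y_j>48\e N_j\bigr)\le e^{-\e N_j}.
\]

The remaining critical boxes are counted deterministically. If $Q$ is critical and $A_Q$ fails, then some box $Q'\subset Q^+$ of the same level has $X_{Q'}>6\theta\ge X_Q+2\theta$. The boxes $Q$ and $Q'$ have the same parent $R$, so one of $X_Q$ and $X_{Q'}$ differs from $X_R$ by more than $\theta$. Let $v_j$ be the average of $(X_Q-X_{\mathrm{parent}(Q)})^2$ over all boxes $Q\subset\Lambda'$ of level $j$. Each box lies in at most nine of the sets $Q^+$, and therefore at most $9v_jN_j/\theta^2$ boxes of level $j$ are critical without $A_Q$ occurring. For fixed $\s$, the averages over nested tilings form a martingale with values in $[0,1]$, so that $\sum_jv_j\le1$. These boxes thus contribute at most $9/(\theta^2n)\le\e$ to $T$. Altogether there is a $\zeta>0$, independent of $i$, such that for large $i$
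\begin{align}\label{Ttail}
\mu(T>50\e)\le e^{-\zeta N}.
\end{align}

\textbf{Iterating the Poincar\'e Inequality.}
We conclude by the level set argument of \cite{GM}. If $\s$ has law $\mu$ and $\s^x$ is obtained by resampling the spin at $x$ from $\g^\s_{\{x\}}$, then $(\s,\s^x)$ is exchangeable. Hence $\E(g)=\sum_x\mathbb E\,(g(\s)-g(\s^x))_+^2$ for local $g$. Let $s\ge\alpha/8$, $h>0$, and $g:=\min\{(F-s)_+/h,1\}$. By \eqref{Ffacts} we have $\Var_\mu(g)\ge\mu(g=0)\mu(g=1)\ge\mu(F\ge s+h)/2$, while \eqref{gradient} and \eqref{Ttail} give
\[
\E(g)\le h^{-2}\mu\bigl(\one\{F>s\}|\nabla F|^2\bigr)\le\frac{M}{Nh^2}\Bigl(50\e\,\mu(F\ge s)+e^{-\zeta N}\Bigr).
\]
With $h^2:=100eC_PM\e/N$, inequality \eqref{PI} becomes
\[
\mu(F\ge s+h)\le e^{-1}\mu(F\ge s)+\frac{e^{-\zeta N}}{50e\e}.
\]
We iterate this $\lfloor\alpha/(8h)\rfloor$ times, starting at $s=\alpha/8$. Since $N\ge L^2/(2p^2)$, the choice \eqref{epschoice} guarantees $\alpha/(8h)\ge9brL$, and we arrive at
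\[
\mu(F\ge\alpha/4)\le e^{1-9brL}+\e^{-1}e^{-\zeta L^2/(2p^2)} .
\]
For large $L$ this contradicts \eqref{Ffacts}.
\end{proof}

We now reduce the thickness of the layer in which the boundary is felt. Let $\delta(\Delta,w)$ be the supremum of $\|\nu-\mu\|_\Delta$ over all $\nu$ that are Gibbs in $\Delta^w$. It is decreasing in $w$.

\begin{lemma}\label{lem:thin}
For all sufficiently large $w$ and all rectangles $\Delta$ with sides at most $w^5$, we have $\delta(\Delta,w)\le1/4$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
Let $\lambda:=7^6+8$ and $\e:=1/(162\lambda^2)$. We say that $(w,n)$ is \emph{good} if $n\ge w$ and $\delta(\Delta,w)\le\e$ for all rectangles $\Delta$ with sides at most $n$.

If $\Delta$ has sides at most $4w$, then there is a square $\Lambda$ of side $8w$ with $\Delta^{2w}\subset\Lambda\subset\Delta^{4w}$. By \eqref{omega}, Markov's inequality, and Lemma \ref{lem:hamming} (ii), we get $\delta(\Delta,4w)\le64\omega(8w)/t+2e^{-cw}$. Hence Lemma \ref{lem:all} shows that $(4w,4w)$ is good for all large $w$.

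We claim that, above a threshold for $w$ that does not depend on $n$,
\begin{align}\label{step}
(w,n)\text{ is good}\quad\Longrightarrow\quad(7w,7^6n)\text{ is good}.
\end{align}
To see this, let first $\Delta$ have sides at most $\lambda n$, and let $\nu$ be Gibbs in $\Delta^{3w}$. The annulus $A=\Delta^{2w}\setminus\Delta^w$ consists of twelve $w\times w$ squares at the corners and four arms. Each arm has thickness $w$, faces a side of $\Delta$, and has the length of that side. We cut each arm into consecutive parts of lengths $n,w,n,w,\dots$, the last of which may be shorter, and we call the first, third, \dots\ parts \emph{pieces}. There are at most $4\lambda$ pieces, and the rest of $A$ consists of at most $4\lambda+12$ rectangles with sides at most $w$.

The $w$-neighborhood of a piece lies in $\Delta^{3w}$ and meets no other piece. Since $(w,n)$ is good, we can couple $\nu$ and $\mu$ successively on the pieces so that they agree on all of them with probability at least $1-8\lambda\e$. Now put $k:=\lfloor\sqrt w\rfloor$. Each remaining rectangle can be tiled by $k\times k$ squares, up to at most $2kw$ sites. We continue the coupling successively on these squares, using \eqref{omega} for both conditional measures. The expected number of disagreements in $A$ outside the pieces is then at most
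\[
(4\lambda+12)\bigl(2\omega(k)w^2+2kw\bigr)=o(w^2).
\]
For large $w$, Markov's inequality and Lemma \ref{lem:hamming} (ii) therefore give
\begin{align}\label{halfstep}
\delta(\Delta,3w)\le9\lambda\e\qquad\text{for all rectangles $\Delta$ with sides at most $\lambda n$.}
\end{align}
Next, let $\Delta$ have sides at most $7^6n$, let $\nu$ be Gibbs in $\Delta^{7w}$, and put $V:=\Delta^{3w}$. For $w\ge r$, the rectangle $V^r$ has sides at most $7^6n+8w\le\lambda n$. By \eqref{halfstep} we can couple $\nu$ and $\mu$ so that they differ on $\partial V$ with probability at most $9\lambda\e$. Again by \eqref{halfstep}, we have $\|\g_V^\xi-\g_V^{\xi'}\|_\Delta\le18\lambda\e$ for all $\xi,\xi'$. Hence $\|\nu-\mu\|_\Delta\le162\lambda^2\e^2=\e$, which proves \eqref{step}.

It follows that there is a $w_*$ such that $(7^lw_*,7^{6l}w_*)$ is good for all $l\ge0$. For large $w$ we choose $l$ with $7^lw_*\le w<7^{l+1}w_*$. Then $7^{6l}w_*\ge w^5$, and the lemma follows.
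\end{proof}

Let $D_L$ be the supremum of $W_V(\g_V^\xi,\g_V^{\xi'})$ over all rectangles $V$ with sides at most $L$ and all $\xi,\xi'$ that differ at a single site. The next proof adapts the idea of \cite{MOS} to the weaker input of Lemma \ref{lem:thin}.

\begin{lemma}\label{lem:flip}
We have $D_L=O(L^{2/3})$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:flip}]
\textbf{Coupling on a Bar.}
We use the bars and sleeves from the proof of Lemma \ref{lem:typical}. For a bar $I$ of length $n$ let $I^\sharp:=I[\lfloor n^{1/4}\rfloor]$. This set does not extend beyond the two ends of $I$. Let $\pi(n)$ be the infimum of $1-\|\nu-\nu'\|_I$ over all such bars and all $\nu,\nu'$ that are Gibbs in $I^\sharp$. By (G3) we have $\pi(n)\ge e^{-brn}$.

For large $n$ put $w:=\lfloor n^{1/4}\rfloor$, and cut $I$ into two end bars of length $w$ and a middle bar $I_0$. Then $I_0^w\subset I^\sharp$ and $n\le w^5$. By Lemma \ref{lem:thin}, we can couple $\nu$ and $\nu'$ to agree on $I_0$ with probability at least $1/2$. The sleeves of the two end bars lie in $I^\sharp$ and are disjoint from each other and from $I_0$. Successive coupling thus gives $\pi(n)\ge\pi(w)^2/2$, that is, $\log(2/\pi(n))\le2\log(2/\pi(w))$. Since $2\sqrt{\log w}\le\sqrt{\log n}$, induction yields a constant $C$ with
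\begin{align}\label{bar}
\pi(n)\ge\exp\bigl(-C\sqrt{\log n}\,\bigr),\qquad n\ge2 .
\end{align}

\textbf{Coupling on Rings.}
Let $L$ be large, let $V$ have sides at most $L$, and let $\xi,\xi'$ differ only at $y$. We may assume $y\in\partial V$. With $d:=\lceil L^{1/6}\rceil$ and $1\le k\le d$ we define
\[
R_k:=\{x\in V:kd<|x-y|\le kd+r\},\qquad Z_k:=\{x\in V:\bigl||x-y|-kd\bigr|<d/2\}.
\]
The zones $Z_k$ are disjoint. We discard an index $k$ if one of the four lines that carry the sides of $V$ has a distance from $y$ that lies in $(kd-d/2,kd+d/2)$. At least $d-4$ indices remain. For each of them, $R_k$ consists of at most $4r^2$ corner sites and at most four bars $I$ of length at most $2d^2+1$. Since $(2d^2+1)^{1/4}=o(d)$, each sleeve $I^\sharp$ lies in $Z_k$ and misses the other bars. By \eqref{bar} and (G3), any two measures that are Gibbs in $Z_k$ can therefore be coupled to agree on $R_k$ with probability at least $\exp(-C'\sqrt{\log L})$.

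We couple $\g_V^\xi$ and $\g_V^{\xi'}$ successively on these rings, from the inside outwards, and stop at the first ring $R_k$ on which the two samples agree. The probability that there is no such ring is at most
\[
\bigl(1-\exp(-C'\sqrt{\log L}\,)\bigr)^{d-4}\le L^{-2}.
\]
If we stop at $R_k$, then the two samples agree on the boundary of $V':=\{x\in V:|x-y|>kd+r\}$, and no spin of $V'$ has been sampled. By (G1) we can make them agree on all of $V'$. Consequently $D_L\le(2d^2+2r+1)^2+1=O(L^{2/3})$.
\end{proof}

The estimate $D_L=o(L)$ is a finite-size condition of the type introduced in \cite{DS}. The remaining arguments are standard, and we include them because our interactions need not be translation invariant.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each of the two statements implies $D_L=o(L)$. For (i) this is Lemma \ref{lem:flip}. For (ii) we apply \eqref{SM} to the sites of $V$ at distance more than $R$ from the site where $\xi$ and $\xi'$ differ. This gives $D_L\le(2R+1)^2+CL^2e^{-\beta R}$, and we take $R$ of order $\log L$. It thus suffices to derive all assertions from the existence of an $L\ge r$ with
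\begin{align}\label{finitesize}
8erLD_L\le L^2/2 .
\end{align}

\textbf{Strong Mixing.}
Let $V$ be finite, $\Delta\subset V$, and $\phi(z):=\exp(-\dist(z,\Delta)/(L+r))$. We choose a coupling of $\g_V^\xi$ and $\g_V^{\xi'}$ that minimizes $\sum_{z\in V}\phi(z)p_z$, where $p_z$ is the probability of a disagreement at $z$. For $z\notin V$ we have $p_z=\one\{\xi_z\ne\xi'_z\}$. Let $B\subset V$ be a rectangle with sides at most $L$. By the triangle inequality, we can resample both configurations in $B$ so that the expected number of disagreements in $B$ is at most $D_L$ times their number in $\partial B$. The result is again a coupling, and so minimality gives
\begin{align}\label{minimal}
\sum_{z\in B}\phi(z)p_z\le eD_L\sum_{y\in\partial B}\phi(y)p_y .
\end{align}
If $V$ is a rectangle, we sum \eqref{minimal} over all $x$ for which $B_x:=V\cap(x+Q_L)$ is nonempty. A site of $V$ lies in $B_x$ for exactly $L^2$ values of $x$, and in $\partial B_x$ for at most $8rL$ values. A site of $\partial V$ lies in $\partial B_x$ for at most $9L^2$ values. Hence \eqref{finitesize} implies
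\[
\|\g_V^\xi-\g_V^{\xi'}\|_\Delta\le\sum_{z\in V}\phi(z)p_z\le18eD_L\sum_{y\in\partial V}\phi(y)p_y ,
\]
which is \eqref{SM}.

\textbf{Weak Mixing and Uniqueness.}
For general $V$ we sum \eqref{minimal} over the squares $x+Q_L\subset V$. With $V':=\{z\in V:\dist(z,V^{\mathsf c})\ge L\}$ we obtain in the same way
\[
\sum_{z\in V'}\phi(z)p_z\le\sum_{y\notin V'}\phi(y)\le\sum_{x\in\Delta}\ \sum_{y:\,|y-x|\ge\dist(\Delta,V^{\mathsf c})-L}e^{-|y-x|/(L+r)} .
\]
This proves \eqref{WM} if $\Delta\subset V'$, and otherwise \eqref{WM} is trivial for a suitable $C$. Letting $V\uparrow\Z^2$, we see that there is only one Gibbs measure $\mu$, and that $\g_V^\xi(f)\to\mu(f)$ for local $f$.

\textbf{The Poincar\'e Inequality.}
Let $V$ be a square and let $n$ be the number of $x$ with $B_x\ne\emptyset$. The kernel $\frac1n\sum_x\g_{B_x}$ is reversible with respect to $\g_V^\xi$. If two configurations differ at one site of $V$, then by the above counts one step of this kernel can be coupled so that their expected Hamming distance is at most $1-(L^2-8rLD_L)/n\le1-L^2/(2n)$. The kernel therefore contracts Lipschitz constants by this factor. Applying this to its non-constant eigenfunctions shows that its spectral gap is at least $L^2/(2n)$. Hence
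\[
\Var_{\g_V^\xi}(f)\le\frac2{L^2}\sum_x\g_V^\xi\bigl(\Var_{\g_{B_x}}(f)\bigr)\le C\sum_{z\in V}\g_V^\xi\bigl((f-E_zf)^2\bigr).
\]
In the last step we used that, by (G3), the measures $\g_{B_x}$ satisfy a Poincar\'e inequality with a constant that depends only on $L$, $b$, and $|S|$. Letting $V\uparrow\Z^2$ gives \eqref{PI}.
\end{proof}

\subsection{Proofs of Section \ref{sec:appl}}

\begin{proof}[Proof of Corollary \ref{cor:coex}]
A spectral gap in $L_2(\mu)$ is inequality \eqref{PI}, which implies uniqueness by Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lsi}]
For translation invariant interactions of finite range, strong mixing on all rectangles implies that the measures $\g_V^\xi$ on squares satisfy the logarithmic Sobolev inequality with a constant that is independent of $V$ and $\xi$, see \cite{LuYau,MO} and \cite[Chapter 4]{Martinelli}. By Theorem \ref{thm:main} this result applies, and letting $V\uparrow\Z^2$ yields \eqref{LSI}. For $\lambda>0$, the formula for $\E$ in the proof of Lemma \ref{lem:all} gives $\E(e^{\lambda f/2})\le\frac{\lambda^2}4\mu(e^{\lambda f})\sum_x\delta_x(f)^2$. Herbst's argument then shows $\log\mu(e^{\lambda(f-\mu(f))})\le\frac{C\lambda^2}{4}\sum_x\delta_x(f)^2$, and Markov's inequality gives the tail bound.
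\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ffiid}]
By uniqueness, $\mu$ is translation invariant. By \cite{Spinka}, a translation invariant Markov random field on $\Z^d$ with finitely many states that satisfies exponential weak spatial mixing, that is, \eqref{WM}, is a finitary factor of an i.i.d.\ field. This settles the nearest-neighbor case. In general, we apply the result to the field $\s'_x:=\s_{\{x\}^r}$, which is a nearest-neighbor Markov field. Conditioning on $\s'$ outside a finite set $V$ amounts to conditioning on $\s$ on $(V^{\mathsf c})^r$, so $\s'$ inherits \eqref{WM} with another constant $C$. Since $\s_x$ is a function of $\s'_x$, the assertion follows.
\end{proof}

\end{document}
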